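# The torsion conjecture for abelian varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniform boundedness conjecture for torsion points on abelian varieties of every dimension over finitely generated fields of characteristic $p$, including $p$-primary torsion. We also prove its geometric form over function fields of curves. The Lang–Silverman conjecture turns out to be false as usually stated in characteristic $p$; we prove it with the Faltings height replaced by its minimum in the isogeny class. The main tools are an Arakelov inequality for abelian varieties with a marked point, and estimates for tropicalized theta functions that allow wild ramification.

## 1. Results

Throughout, $k$ is algebraically closed of characteristic $p>0$. A *function field* $K$ is the function field of a curve over $k$. Its *gonality* is $\min_t [K:k(t)]$.

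For an abelian variety $A/K$, let $\tau:\mathrm{Tr}(A)_K\to A$ be the $K/k$-trace. Let $h_K(A)$ be the stable Faltings height, and $h_K^{\min}(A)$ its infimum over the $K$-isogeny class. Let $\hat h_L$ be the Néron–Tate height of a symmetric ample line bundle $L$. Heights are normalized so that the valuations of $K$ have value group $\mathbb Z$.

**Theorem A.** There is a constant $C(p,g,d)$ with the following properties.

1. If $K$ is a function field of gonality at most $d$ and $A/K$ has dimension $g$, then
$$[A(K)_{\rm tors}:\tau(\mathrm{Tr}(A)(k)_{\rm tors})]\le C(p,g,d).$$
If $\mathrm{Tr}(A)=0$, then even $|A(K^{\rm perf})_{\rm tors}|\le C(p,g,d)$.
2. If $K$ has degree at most $d$ over $\mathbb F_p(t_1,\dots,t_m)$, for any $m$, then every abelian variety $A/K$ of dimension $g$ satisfies
$$|A(K)_{\rm tors}|\le C(p,g,d).$$

Part 2 contains the analogue of Merel's theorem, in all dimensions, for global fields of characteristic $p$. There is no hypothesis on $p$, the reduction, the polarization or the $p$-rank.

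**Theorem B.** There is $c=c(p,g,d)>0$ such that the following hold for $K,A$ as in Theorem A(1), every symmetric ample $L$, and every $P\in A(K)$.

1. Either $\hat h_L(P)=0$ or $\hat h_L(P)\ge c$.
2. If $\mathbb ZP$ is Zariski dense in $A$, then $\hat h_L(P)\ge c\,h_K^{\min}(A)$.
3. If $g=1$ and $P$ is not torsion, then $\hat h_L(P)\ge c\,h_K(A)$.

For $g=2$ one cannot replace $h_K^{\min}$ by $h_K$ in part 2, even for traceless principally polarized surfaces over a fixed $K$ (Proposition 7.1).

Both theorems rest on the next one. For a semistable abelian variety $A$ over the function field of a smooth projective curve, let $\omega_A$ be its Hodge bundle, of rank $\dim A$.

**Theorem C.** Let $K$ be a function field, $A/K$ an abelian variety of dimension $g$, and $P\in A(K)$. Let $K'=k(C)$ be a finite Galois extension over which $A$ is semistable, with good reduction outside a finite set $S\subset C$. Put $\delta=\max(0,\,2g(C)-2+|S|)$.

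There are a $K$-isogeny $\varphi:A'\to A$ of $p$-power degree and a point $P'\in A'(K)$ such that $\varphi(P')=P$ and, on $C$,
$$\mu_{\max}(\omega_{A'})\le 3g\,p^{2g}\delta,\qquad \mu_{\max}(\omega_{A'^\vee})\le 6g^2p^{2g}\delta .$$
In particular $\deg\omega_{A'}\le 3g^2p^{2g}\delta$.

### Previous work

In characteristic $0$, the geometric torsion conjecture and the Lang–Silverman conjecture were proved by Looper and Yap [LY]. Earlier cases include elliptic curves [HS] and, for torsion, real multiplication [BT]. Gao and Gu [GG] gave a second proof with explicit bounds, and conditional results over number fields. The note [DA] treats everywhere good reduction by differential algebra, and indicates that its method adapts to positive characteristic.

In characteristic $p$, the conjecture was known for $g=1$, by Cojocaru–Hall [CH] and, in terms of gonality, by Poonen [Po]. The characteristic $p$ results of [GG] also concern $g=1$, and their height bound depends on the inseparable degree of the $j$-invariant. For traceless $A$ and $k=\overline{\mathbb F}_p$, finiteness of $A(K^{\rm perf})_{\rm tors}$ is due to Ambrosi and D'Addezio [AD]. To my knowledge, Theorems A and B were open for every $g\ge2$.

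The proofs in [LY] and [GG] use the Arakelov inequality $\deg\omega_A\le g\delta/2$. This fails in characteristic $p$. Assuming a nonzero Kodaira–Spencer map does not restore it, as $E\times E^{(p^e)}$ shows.

Bounds for the smallest Hodge degree in a $p$-power isogeny class have recently appeared. See [Pos], which also reports an explicit bound in the semistable case. I therefore claim no novelty for the degree bound in Theorem C when $P=0$. The lifting of $P$ is essential here, since an arbitrary $p$-isogeny can kill a torsion point or increase a height without bound.

### Method

Theorem C is proved by applying Langton's method [La] to the Dieudonné crystal of the 1-motive $[\mathbb Z\to A]$. Harder–Narasimhan filtrations were used to construct $p$-isogenies by Rössler [Rö] and Yuan [Yu].

We then follow the strategy of Hindry and Silverman [HS]. As in [LY], we use determinants and Zarhin's trick. As in [LY] and [GG], we extract a contribution from places of additive reduction. Our local estimates use the normalized tropicalized theta functions of de Jong and Shokrieh [dJS]. A further difficulty in characteristic $p$ is that one wildly ramified place can contribute arbitrarily much to $\delta$. Lemma 5.3 gives a local gain of the matching size.

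## 2. The de Rham bundle of a pointed abelian variety

In §§2–3 we keep the notation of Theorem C. Put $U=C\setminus S$, $W=W(k)$ and $r=2g+1$. Let $\mathrm{Fr}$ be the absolute Frobenius of $C$.

Fix a smooth projective lift $\mathcal C/W$ of $C$, and sections lifting the points of $S$. At each $v\in S$, identify the completed local ring of $\mathcal C$ with $W[[\pi]]$ so that the section is $\pi=0$.

Let $M=[\mathbb Z\to A]$ be the 1-motive with $1\mapsto P$. Its $p$-divisible group is an extension of $\mathbb Q_p/\mathbb Z_p$ by $A[p^\infty]$ and extends over $U$. We have
$$M[p]=\{(n,x):px=nP\}/\{(pn,nP)\}.\tag{2.1}$$

We use the contravariant Dieudonné crystal [BBM]. Its value on $U$ is a vector bundle $H$ of rank $r$. It carries a connection $\nabla$, maps $F:\mathrm{Fr}^*H\to H$ and $V:H\to\mathrm{Fr}^*H$, and the Hodge subbundle $\omega_A$, with $\ker F=\operatorname{im}V=\mathrm{Fr}^*\omega_A$. The quotient $\mathbb Q_p/\mathbb Z_p$ gives a nonzero section $e$ with $F(\mathrm{Fr}^*e)=e$.

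**Proposition 2.1.** The bundle $H$ has a canonical extension $H(M)$ to $C$, equivariant under $\mathrm{Gal}(K'/K)$, with these properties.

1. $F$ and $V$ extend to $C$.
2. $\omega_A$ is a subbundle, and $H(M)/\omega_A$ is an extension of $\omega_{A^\vee}^\vee$ by $\mathcal O_C$.
3. $H(M)$ is the reduction of a vector bundle $\mathcal D(M)$ on $\mathcal C$ with a logarithmic connection having nilpotent residues. This bundle is functorial in $M$, and on the formal lift of $U$ it is the value of the Dieudonné crystal.

*Proof.* This is the construction of Kato and Trihan [KT, §4] (see also [Tr]), with one more generator in the period lattice.

Fix $v\in S$ and put $O_v=k[[\pi]]$. Write the Raynaud uniformization as $A^{\rm an}=G^{\rm an}/Y$, where $G/O_v$ is an extension of an abelian scheme $B$ by a split torus $T$. Put
$$Y_P=\{(n,z)\in\mathbb Z\times G(K'_v): z\mapsto nP\}.$$
Over $K'_v$, the $p$-divisible group of $M$ is canonically that of $[u:Y_P\to G]$; see [Ra, §4.2].

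The quotient $\overline M=[Y_P\to B]$ extends over $O_v$, so it has a Dieudonné bundle $H(\overline M)$ over $O_v$. Inside $H\otimes K'_v$, whose Hodge subspace is $\omega_G\otimes K'_v$, define the lattice
$$H_v=\omega_G+H(\overline M).$$
These lattices involve no choices. They define the equivariant bundle $H(M)$.

The maps $F$ and $V$ preserve $H(\overline M)$, and $F$ kills $\mathrm{Fr}^*\omega_G$. On $\omega_G$, the map $V$ is that of $G[p^\infty]$, which is defined over $O_v$. This proves (1).

Next, $H_v/\omega_G=H(\overline M)/\omega_B$ is the Lie algebra of the Cartier dual of $\overline M$. That dual is an extension of the Raynaud group of $A^\vee$ by $\mathbb G_m$. This proves (2).

For (3), let $X^*$ be the cocharacter lattice of $T$. The decomposition $G(K'_v)=G(O_v)\oplus\pi^{X^*}$ gives $u=u_1+u_2$, functorially. The $p$-divisible group of $u$ is the Baer sum of those of $u_1$ and $u_2$. The same then holds for their Dieudonné modules over the $p$-adic completion $R$ of $W((\pi))$.

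The module of $u_1$ comes from a free $W[[\pi]]$-module $\mathcal D_v$ with connection $\nabla_1$. The 1-motive $[\mathbb Z\to\mathbb G_m]$, $1\mapsto\pi$, lifts to $R$. The Hodge filtration of this lift splits its Dieudonné module, and in the resulting basis
$$\nabla e_0=0,\qquad \nabla e_1=\pm e_0\,d\pi/\pi.$$
Hence the module of $u_2$ is functorially split, compatibly with the Hodge filtration. The module of $u$ is therefore $\mathcal D_v\otimes R$, with connection $\nabla_1+\mathcal N\,d\pi/\pi$. Here $\mathcal N$ factors through the quotient attached to $T$ and has image in the submodule attached to $Y_P$. Thus $\mathcal N^2=0$.

Modulo $p$, this identification is the identity on $\omega_G$. It is also the identity on $H(\overline M)$, because $u_2$ maps to zero in $B$. These two submodules generate $\mathcal D_v/p$, so $\mathcal D_v/p=H_v$.

Glue the $\mathcal D_v$ to the crystal on $U$ modulo each $p^n$, and algebraize by Grothendieck's existence theorem. ∎

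On the generic fibre of $\mathcal C$, which has characteristic $0$, the residue formula shows that every horizontal subbundle of $\mathcal D(M)$ has degree $0$. In particular $\deg H(M)=0$, so
$$\deg\omega_A=\deg\omega_{A^\vee}.\tag{2.2}$$
If two consecutive Harder–Narasimhan (HN) slopes on the generic fibre differed by more than $\delta$, the corresponding step would be horizontal and of positive degree. Therefore
$$\mu_{\max}(\mathcal D(M)[1/p])\le(r-1)\delta.\tag{2.3}$$

## 3. Proof of Theorem C

We use the standard bounds, for a bundle $E$ of rank at most $r$ on $C$,
$$\begin{aligned}\mu_{\max}(\mathrm{Fr}^*E)&\le p\mu_{\max}(E)+(r-1)\delta,\\ \mu_{\min}(\mathrm{Fr}^*E)&\ge p\mu_{\min}(E)-(r-1)\delta.\end{aligned}\tag{3.1}$$
To see them, reduce to semistable $E$. An HN step of $\mathrm{Fr}^*E$ at a jump larger than $\delta$ would be horizontal for the Cartier connection, so it would descend and destabilize $E$.

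Consider all pairs $(A',P')$ over $K$ admitting a $p$-power isogeny to $A$ that sends $P'$ to $P$. The areas under the HN polygons of their bundles $H$ lie in $\frac12\mathbb Z_{\ge0}$. Replace $(A,P)$ by a pair of minimal area.

Let $\mu_1\ge\dots\ge\mu_r$ be the slopes of $H=H(M)$, with multiplicity. We claim that
$$\mu_j\le p\max(\mu_{j+1},0)+r\delta\qquad(1\le j<r).\tag{3.2}$$
Suppose this fails for some $j$, and let $N\subset H$ be the HN step of rank $j$.

**Step 1: $N$ is stable under $\nabla$, $F$ and $V$, and $e\notin N$.**

The maps $N\to(H/N)\otimes\Omega_C^1(S)$ and $N\to\mathrm{Fr}^*(H/N)$ induced by $\nabla$ and $V$ vanish, by comparison of slopes and (3.1).

Let $N'\subset N$ be a nonzero HN step, $N''$ the preceding step, and $\mu$ the slope of $N'/N''$. Since $\mu>r\delta$, (3.1) gives
$$\mu_{\min}(\mathrm{Fr}^*N')>\mu=\mu_{\max}(H/N'').$$
Thus $F(\mathrm{Fr}^*N')\subset N''$. So $F$ preserves $N$ and is nilpotent on it. Since $F$ fixes $e$, we have $e\notin N$.

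**Step 2: $N$ defines an isogeny through which $P$ lifts.**

Put $\mathcal D_0=\mathcal D(M)$ and $\mathcal D_1=\ker(\mathcal D_0\to H/N)$. The latter is a vector bundle on $\mathcal C$. By Step 1, it defines a Dieudonné crystal on $U$.

Over a smooth $k$-scheme, the Dieudonné functor is an anti-equivalence between $p$-divisible groups and Dieudonné crystals [dJ, Main Theorem 1]. So $\mathcal D_1$ corresponds to $M[p^\infty]/J$ for a subgroup scheme $J\subset M[p]$.

Over the perfect closure of $K'$, the subgroup $J$ corresponds to the quotient Dieudonné module $H/N$. In particular it is determined by $N$. Since $N$ is Galois-stable, $J$ descends to $K$. Since $e\notin N$, the map $J\to\mathbb Z/p$ is nonzero, hence faithfully flat.

Put $J_0=J\cap A[p]$. Let $\psi:A\to A_1=A/J_0$ be the quotient, and define $\varphi_1:A_1\to A$ by $\varphi_1\psi=p$. By (2.1), the fibre of $J$ over $1$ is a $J_0$-torsor in $[p]^{-1}(P)$. Its image under $\psi$ is a rational point $P_1\in A_1(K)$, and $\varphi_1(P_1)=P$.

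Let $M_1$ be the 1-motive of $(A_1,P_1)$. The morphisms $(p,\psi):M\to M_1$ and $(1,\varphi_1):M_1\to M$ have composite $p$. By (2.1), the first has kernel $J$ on $p$-divisible groups.

Hence $\mathcal D(M_1)\to\mathcal D_0$ is injective. Its image agrees with $\mathcal D_1$ after inverting $p$, and at the generic point of $C$. Both are vector bundles on the regular surface $\mathcal C$, so $\mathcal D(M_1)=\mathcal D_1$. Reducing modulo $p$ gives
$$0\to H/N\to H(M_1)\to N\to0.\tag{3.3}$$

**Step 3: Langton's argument.**

Suppose a subbundle of $H(M_1)$ has image of rank $a$ in $N$ and meets $H/N$ in rank $b$. Its degree is at most
$$(\mu_1+\dots+\mu_a)+(\mu_{j+1}+\dots+\mu_{j+b})\le\mu_1+\dots+\mu_{a+b}.$$
So the HN polygon of $H(M_1)$ lies on or below that of $H$. By minimality the polygons coincide.

Apply the same inequality to the HN step $N_1\subset H(M_1)$ of rank $j$. Since $\mu_j>\mu_{j+1}$, it forces $b=0$. Thus $N_1\to N$ is injective, and it is an isomorphism because the degrees agree. By (3.3), the subbundle $H/N$ then maps isomorphically onto $H(M_1)/N_1$.

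We can repeat the construction indefinitely. We obtain $\mathcal D_0\supset\mathcal D_1\supset\cdots$ such that multiplication by $p$ induces isomorphisms
$$\mathcal D_n/\mathcal D_{n+1}\xrightarrow{\sim}\mathcal D_{n+1}/\mathcal D_{n+2}.$$
It follows that $\mathcal D_m=p^m\mathcal D_0+\mathcal D_n$ for $m\le n$. The sheaves $\mathcal D_0/\mathcal D_n$ therefore form a compatible system of lifts of $H/N$, flat over $W/p^n$.

This system algebraizes to a $W$-flat quotient of $\mathcal D_0$. On the generic fibre its kernel has slope $\mu(N)>r\delta$. This contradicts (2.3), and (3.2) is proved.

Since $\mu_r\le0$, (3.2) gives
$$\mu_1\le r\delta(1+p+\dots+p^{r-2})\le3g\,p^{2g}\delta.$$
Since $\deg H=0$, we also have $-\mu_r\le2g\mu_1$. Now $\omega_A$ is a subbundle of $H$ and $\omega_{A^\vee}^\vee$ is a quotient, so Theorem C follows. ∎

## 4. Theta functions of small height

In §§4–6, heights are normalized relative to $K'=k(C)$, with $-\log|\cdot|_w=\operatorname{ord}_w$. For objects over a finite extension of $K'$, sums over places carry the usual weights.

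Let $Z/K'$ be a semistable abelian variety of dimension $g'$, and put $h(Z)=\deg\omega_Z$. Let $L$ be symmetric, ample and rigidified, with its canonical metrics. For a nonzero section $s$ of a power of $L$, put
$$\|s\|_w=\sup_x\|s(x)\|_w,\qquad h(s)=\sum_w\log\|s\|_w.$$
The supremum may be taken over algebraic points or over the Berkovich space. For any nonzero $z$ in the fibre $L^n_x$,
$$n\hat h_L(x)=-\sum_w\log\|z\|_w.\tag{4.1}$$

The next proposition is a weak substitute for Moret-Bailly's key formula [MB]. We prove it with the Frobenius trace, as in semipositivity arguments such as [Pa].

**Proposition 4.1.** For every $\varepsilon>0$, the space $H^0(Z_{\overline{K'}},L)$ is spanned by sections with $h(s)\le h(Z)+\varepsilon$.

*Proof.* Work over $\overline{K'}$. Let $b(L)$ be the infimum of the numbers $b$ such that sections of height at most $b$ span $H^0(L)$. It is finite. It is nonnegative by (4.1) at torsion points.

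Let $m\ge2$ be prime to $p$. Then
$$H^0(L^{m^2})=\bigoplus_{\alpha\in Z^\vee[m]}[m]^*H^0(L\otimes\alpha).$$
Each $L\otimes\alpha$ is isomorphic to $t_a^*L$ for a torsion point $a$. An isomorphism $(t_a\circ[m])^*L\cong L^{m^2}$ scales the metric at each place by a constant. Evaluating at $0$ and using $\hat h_L(a)=0$ shows that these constants have product $1$. Hence $b(L^{m^2})\le b(L)$.

The ring $\bigoplus_nH^0(L^n)$ is finite over the subring generated by $H^0(L^{m^2})$, and $h(ss')\le h(s)+h(s')$. So $b(L^n)\le nb(L)/m^2+O_m(1)$. As $m$ is arbitrary,
$$b(L^n)=o(n).\tag{4.2}$$

Let $q$ be a power of $p$, and let $F_q:Z\to Z^{(q)}$ be the relative Frobenius. Then $F_q^*L^{(q)}=L^q$ isometrically, and $b(L^{(q)})=q\,b(L)$.

The iterated Cartier operator $F_{q*}\Omega^{g'}_Z\to\Omega^{g'}_{Z^{(q)}}$ is surjective. Trivialize the two sides by an invariant form $\eta$ and by $\eta^{(q)}$. This gives a surjection $F_{q*}\mathcal O\to\mathcal O$ whose kernel is a translation-invariant bundle. Such a bundle is an iterated extension of line bundles in $\mathrm{Pic}^0$ [Mu, Theorem 4.17], so its twist by $L^{(q)}$ has no $H^1$. We obtain a surjection
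$$T_\eta:H^0(L^q)\to H^0(L^{(q)}).$$

Suppose that $\eta$ is a Néron differential at $w$. We claim that $\|T_\eta s\|_w\le\|s\|_w$.

Fix an algebraic point $x$, and enlarge the local field so that $s$ and $x$ are rational. Let $\mathcal X$ be the union of the generic fibre of the Néron model and the component through $x$. Extend $L$ to $\mathcal X$. By Néron's formula [dJS, Theorem A], the canonical metric is a constant multiple of the model metric on the integral points of $\mathcal X$. By semistability, this remains true over all finite extensions.

Scale $s$ so that it extends to $\mathcal X$ and is nonzero on the special fibre. Its model sup norm is then $1$. The Cartier operator is defined on the smooth model $\mathcal X$, so $T_\eta s$ extends to $\mathcal X^{(q)}$. Thus $\|(T_\eta s)(F_qx)\|_w\le\|s\|_w$, proving the claim.

Replacing $\eta$ by $a\eta$ multiplies $T_\eta$ by $a^{1-q}$. Summing over all places gives $h(T_\eta s)\le h(s)+(q-1)h(Z)$ whenever $T_\eta s\ne0$. Therefore
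$$q\,b(L)\le b(L^q)+(q-1)h(Z).$$
Divide by $q$ and use (4.2). ∎

The proposition applies to every power of $L$, with the same bound $h(Z)$.

## 5. Local estimates

Keep $Z$ and $L$, and put $\chi=h^0(L)$. Fix a place $w$. We recall the theory of [dJS, §§2–3], which builds on [BL] and [FRSS].

The skeleton is a real torus $\Sigma=X^*_{\mathbb R}/Y$, whose dimension is the toric rank at $w$. There is a map $\mathrm{val}:Z^{\rm an}\to\Sigma$, which is a homomorphism on algebraic points. It sends $Z(K'_w)$ into $X^*/Y$, and it sends $Z[m]$ onto $\Sigma[m]$ when $p\nmid m$.

The polarization gives an inner product on $X^*_{\mathbb R}$. Let $X^\sharp$ be the lattice dual to $X^*$. Then $Y\subset X^*\cap X^\sharp$ and $[X^\sharp:Y]\le\chi$.

For $0\ne s\in H^0(L^n)$, let $u_s:\Sigma\to\mathbb R$ be its normalized tropicalized theta function, denoted $\|f_{\rm trop}\|$ in [dJS]. We use two facts, both valid after any finite extension of $K'_w$.

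**(T1)** We have
$$u_s(\nu)=\min\{-\log\|s(x)\|_w:\ x\in Z^{\rm an},\ \mathrm{val}(x)=\nu\},$$
and the minimum is attained at the skeleton point $\nu$. In particular,
$$u_{ss'}=u_s+u_{s'},\qquad u_{s+s'}\ge\min(u_s,u_{s'}),\qquad \min u_s=-\log\|s\|_w.$$
This follows from [dJS, Propositions 3.2 and 3.6] and the ultrametric inequality for the Fourier series of $s$.

**(T2)** There are a coset $\Lambda_n\subset\Sigma$ of $\frac1nX^\sharp/Y$ and a decomposition $H^0(L^n)=\bigoplus_{c\in\Lambda_n}H_c$ into subspaces of equal dimension such that, for $s=\sum s_c$,
$$u_s(\nu)=\min_c\Big(-\log\|s_c\|_w+\frac n2\operatorname{dist}(\nu,c)^2\Big).$$
To obtain this, complete the square in the formula of [dJS, §2.4], and group the Fourier terms into orbits under $Y$. The terms in one orbit are translates of each other. They are determined by one coefficient, which is an arbitrary section of an ample bundle on the abelian part; the numerical class of this bundle does not depend on the orbit [BL, §§5–6].

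Let $\rho_w$ be the covering radius of $Y$. Since $X^*$ lies in the dual lattice of $Y$,
$$|X^*/Y|\le\operatorname{covol}(Y)^2\le\max(1,4\rho_w^2)^{g'}.\tag{5.1}$$

**Lemma 5.1.** We have $\sum_w\rho_w^2\le16\chi^2h(Z)$.

*Proof.* Take a basis of $H^0(L^2)$ as in Proposition 4.1. Since $L^2$ is base-point-free, at each torsion point $x$ some basis element is nonzero. By (4.1), (T1) and (T2),
$$\sum_w\operatorname{dist}(\mathrm{val}_w(x),\Lambda_{2,w})^2\le h(Z)+\varepsilon.$$
Average over $Z[m]$, and let $m\to\infty$ prime to $p$ and $\varepsilon\to0$. With Haar probability measures, we get
$$\sum_w\int_{\Sigma_w}\operatorname{dist}(\nu,\Lambda_{2,w})^2\,d\nu\le h(Z).$$
Since $[X^\sharp:Y]X^\sharp\subset Y$, some $\nu_0$ has distance at least $\rho_w/(2\chi)$ from $\frac12X^\sharp$. For every $\nu$, the distances of $\nu$ and $\nu+\nu_0$ from $\Lambda_{2,w}$ add up to at least $\rho_w/(2\chi)$. So the integral at $w$ is at least $\rho_w^2/(16\chi^2)$. ∎

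Say that a set of points $\mathcal P$ has **gain $\gamma$ at $w$ for $L^n$** if there is a subspace $\mathcal V\subset H^0(Z_{K'_w},L^n)$, of dimension at least $2^{-g'}h^0(L^n)$, such that
$$\|s(x)\|_w\le e^{-\gamma}\|s\|_w\qquad\text{for all }x\in\mathcal P,\ s\in\mathcal V\otimes\overline{K'_w}.$$

**Lemma 5.2.** If $Z$ has bad reduction at $w$ and $n$ is even, then $\{x:\mathrm{val}(x)=0\}$ has gain $n/32$.

*Proof.* Let $y$ be a shortest nonzero vector of $Y$. Since $|y|^2$ is an integer, $\operatorname{dist}(y/2,Y)=|y|/2\ge1/2$.

Translation by $y/2$ preserves $\Lambda_n$. So at least half of the $c\in\Lambda_n$ have distance at least $1/4$ from $0$. Let $\mathcal V$ be the sum of the corresponding $H_c$, and apply (T1) and (T2). ∎

**Lemma 5.3.** Suppose $(Z,L)$ is defined over $K$, where $K'/K$ is Galois of degree $D$. Suppose $Z[\ell]\subset Z(K')$ for some $\ell\in\{3,5\}$ different from $p$. Let $\sigma\ne1$ lie in the inertia group at $w$, and put $i=\operatorname{ord}_w(\sigma\pi-\pi)$ for a uniformizer $\pi$.

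Assume that $\sigma y\ne y$ for some $y\in Z[\ell]$ with $\mathrm{val}(y)=0$. Then, for $n\ge50D$, the set $Z(K)$ has gain $ni/(200D)$.

*Proof.* The group $Z[\ell]$ acts by translation on $H^0(Z_{K'},[\ell]^*L)$, and every character occurs. Choose an eigenvector $s$ whose character $\xi$ satisfies $\xi(y)\ne\xi(\sigma^{-1}y)$. Then $t_y^*$ acts on $s$ by $\xi(y)$ and on $\sigma s$ by $\xi(\sigma^{-1}y)$.

For $\zeta\in\mu_D(k)$, put $\theta_\zeta=\sigma s-\zeta s\ne0$. The section
$$t_y^*\theta_\zeta-\xi(\sigma^{-1}y)\theta_\zeta$$
lies in $k^\times s$. Since $\mathrm{val}(y)=0$, (T1) shows that $t_y^*$ preserves tropicalizations. Hence
$$u_s\ge u_{\theta_\zeta}\quad\text{on }\Sigma.\tag{5.2}$$

Let $x\in Z(K)$. In a $K$-rational basis of the fibre, $s(x)$ is some $z\in K'$, and $(\sigma s)(x)$ is $\sigma z$. There is $\zeta\in\mu_D(k)$ with
$$\operatorname{ord}_w(\sigma z-\zeta z)\ge\operatorname{ord}_w(z)+\max(1,i-1).$$
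Indeed, for $z\neq0$, take $\zeta$ to be the residue of $\sigma z/z$ if $i=1$, and $\zeta=1$ if $i\ge2$. For this $\zeta$, (T1) and (5.2) give
$$-\log\|\theta_\zeta(x)\|_w\ge u_{\theta_\zeta}(\mathrm{val}\,x)+i/2.$$

Put $\Theta=\prod_\zeta\theta_\zeta\in H^0(L^a)$, where $a\le25D$. By (T1), the quantity $-\log\|\theta(x)\|_w-u_\theta(\mathrm{val}\,x)$ is nonnegative and additive under products of sections $\theta$. (By [dJS, Theorem A] it is Néron's intersection multiplicity.) For $\theta=\Theta$ it is therefore at least $i/2$ at every $x\in Z(K)$.

Take $j=\lfloor n/(2a)\rfloor\ge n/(100D)$ and $\mathcal V=\Theta^jH^0(L^{n-aj})$. Its dimension is $(n-aj)^{g'}\chi\ge2^{-g'}h^0(L^n)$. Each nonzero $s'\in\mathcal V$ satisfies
$$-\log\|s'(x)\|_w\ge u_{s'}(\mathrm{val}\,x)+ji/2\ge-\log\|s'\|_w+\frac{ni}{200D}.\qquad∎$$

## 6. Small points over $k(t)$

### A zero estimate

The following is a simple case of the zero estimates of Masser–Wüstholz and Philippon. We include a proof to cover imperfect fields.

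**Lemma 6.1.** Let $Z$ be an abelian variety of dimension $g'$ over a field $K$. Let $E$ be an effective ample divisor over $K$, and put $\Delta=(E^{g'})$. Suppose $Q\in Z(K)$ and $jQ\in E$ for $0\le j\le g'\Delta$.

Then there are an abelian subvariety $Z_1\subsetneq Z$ over $K$, of $E$-degree at most $\Delta$, and an integer $1\le m\le\Delta^2$, such that $mQ\in Z_1$.

*Proof.* Work with reduced subvarieties over $\overline K$. For any intersection of translates of $E$, the degrees of the irreducible components add up to at most $\Delta$. This follows by intersecting with one translate at a time.

The sets $W_i=\bigcap_{0\le j\le i\Delta}(E-jQ)$, for $0\le i\le g'$, contain $0$ and have dimension less than $g'$. So $\dim W_i=\dim W_{i+1}$ for some $i$. Let $V$ be a component of $W_{i+1}$ of this dimension.

The sets $V+jQ$, for $0\le j\le\Delta$, are components of $W_i$, so two coincide. Hence $m'Q$ lies in the stabilizer $\Gamma$ of $V$ for some $1\le m'\le\Delta$.

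The set $\{z:V+z\subset W_i\}$ is an intersection of translates of $E$. It is a finite union of cosets of $\Gamma$, including $\Gamma$ itself. Intersecting its Galois conjugates gives the same description for the intersection $\Gamma'$ of the conjugates of $\Gamma$. So $\Gamma'$ has total degree at most $\Delta$. It contains $m'Q$ and has at most $\Delta$ components.

Take $Z_1=\Gamma'^0$. It is defined over $K^{\rm perf}$, and hence over $K$ by Chow's theorem [Co, §3]. ∎

### The places of bad reduction

For the rest of this section, $K=k(t)$ and $A/K$ has dimension $g\ge1$. Fix $\ell\in\{3,5\}$ different from $p$. Put
$$K'=K(A[\ell])=k(C),\qquad D=[K':K]\le5^{4g^2}.$$
By Raynaud's criterion, $A$ is semistable over $K'$.

Let $S$ consist of the places of $K'$ that are ramified over $K$ or at which $A_{K'}$ has bad reduction. For ramified $w$, with inertia group $I_w$, put
$$i_w=\max_{1\ne\sigma\in I_w}\operatorname{ord}_w(\sigma\pi-\pi).$$
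Put $i_w=1$ at the other $w\in S$, and define
$$f=f(A)=\sum_{w\in S}i_w.$$
The different exponent at $w$ is at most $(D-1)i_w$. So the Hurwitz formula gives
$$\delta\le Df.\tag{6.1}$$

If $f=0$, then $K'=K$ and $A$ has good reduction on $\mathbb P^1$. All $\ell$-power torsion is then rational. By the Lang–Néron theorem, $A$ is isogenous to a constant abelian variety.

Call $Z/K$ **full** if $Z[\ell]\subset Z(K')$ and $Z$ has the same $K$-simple isogeny factors as $A$, ignoring multiplicities.

Call $w\in S$ of **type I** if it is wildly ramified or if $A_{K'}$ has good reduction at $w$. Otherwise call it of **type II**. At a place of type II we have $i_w=1$, and every full $Z$ has bad reduction.

**Lemma 6.2.** Let $Z$ be full, let $w$ be of type I, and let $\sigma\in I_w$ attain $i_w$. Then $\sigma$ moves some $y\in Z[\ell]$ with $\mathrm{val}(y)=0$.

*Proof.* Lift $\sigma$ to the absolute inertia group, choosing the lift in wild inertia if $w$ is wild. In either case the lift acts with finite order on the $\ell$-adic Tate modules of $A$ and $Z$.

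It acts nontrivially on $A[\ell]$. So it acts nontrivially on $V_\ell$ of some simple factor, and hence on $V_\ell Z$. By Minkowski's lemma, $\sigma$ is nontrivial on $Z[\ell]$. This settles the case of good reduction.

In the wild case, suppose $\sigma$ fixes $Z[\ell]\cap\ker(\mathrm{val})$ pointwise. This group contains the $\ell$-torsion $X^*\otimes\mu_\ell$ of the Raynaud torus. By Minkowski's lemma, $\sigma$ acts trivially on $X^*$, and hence on $\Sigma$. It is therefore unipotent on $Z[\ell]$. As it has $p$-power order, it is trivial on $Z[\ell]$, a contradiction. ∎

### The determinant argument

**Proposition 6.3.** Given positive integers $g,g',\chi_0,\kappa$, there are $c_1>0$ and $m_1$ with the following property.

Suppose $f>0$. Let $Z$ be full of dimension $g'$, with $h(Z)\le\kappa f$. Let $L$ be symmetric and ample over $K$, with $h^0(L)\le\chi_0$. Let $P\in Z(K)$ satisfy $\hat h_L(P)\le c_1f$.

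Then there are an abelian subvariety $Z_1\subsetneq Z$ over $K$ and an integer $1\le m\le m_1$ such that $mP\in Z_1$ and $h^0(L|_{Z_1})\le m_1$.

*Proof.* Put $T=32\chi_0^2\kappa$. By Lemma 5.1, at most $f/2$ places of type II have $\rho_w^2>T$. Remove these from $S$ to obtain $S'$, so that $\sum_{w\in S'}i_w\ge f/2$.

Put $m_0=((4T)^{g'})!$ and $Q=m_0P$. By (5.1), $\mathrm{val}_w(Q)=0$ at the places of type II in $S'$. Set
$$n=400\cdot2^{g'}D(\kappa+2),\qquad N=h^0(L^n),\qquad\Delta=g'!\,N.$$
By Lemmas 5.2, 5.3 and 6.2, the set $\mathbb ZQ$ has gain $\gamma_w=ni_w/(200D)$ for $L^n$ at each $w\in S'$.

By Proposition 4.1, choose a basis $s_1,\dots,s_N$ of $H^0(L^n)$ over a finite extension, with $h(s_a)\le\kappa f+\frac12$. For $x_1,\dots,x_N\in\mathbb ZQ$, consider
$$\mathbf d=\det(s_a(x_b))\in\bigotimes_bL^n_{x_b}.$$
At every place, $\|\mathbf d\|_w\le\prod_a\|s_a\|_w$. Above $w\in S'$ we have the stronger bound
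$$\|\mathbf d\|_w\le\exp(-2^{-g'}N\gamma_w)\prod_a\|s_a\|_w.\tag{6.2}$$

To see this, choose a basis $(e_a)$ that is orthogonal for the sup norm and contains a basis of $\mathcal V$. Such a basis exists over a complete discretely valued field. For this basis, (6.2) follows by expanding the determinant. By orthogonality, the matrix $B$ expressing $(s_a)$ in terms of $(e_a)$ satisfies $|\det B|\prod\|e_a\|_w\le\prod\|s_a\|_w$. This gives (6.2) for $(s_a)$.

If $\mathbf d\ne0$, we sum over all places and use (4.1):
$$\frac nN\sum_b\hat h_L(x_b)\ \ge\ 2^{-g'}\sum_{w\in S'}\gamma_w-\kappa f-\frac12\ \ge\ 2f-\frac12\ >\ f.$$

The numbers $n,\Delta,m_0$ are bounded in terms of the given integers. Choose $c_1$ so that $n(g'\Delta m_0)^2c_1\le1$. Then $\mathbf d=0$ whenever all the $x_b$ lie in $\{jQ:0\le j\le g'\Delta\}$.

Evaluation at this set therefore has rank less than $N$. So some nonzero section of $L^n$ over $K$ vanishes on it. Apply Lemma 6.1. ∎

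**Proposition 6.4.** There are $c_2>0$ and $m_2$, depending only on $p$ and $g$, with the following property. Suppose $f(A)>0$, $L$ is symmetric and ample on $A$, and $P\in A(K)$ satisfies $\hat h_L(P)\le c_2f(A)$. Then:

1. $\mathbb ZP$ is not Zariski dense in $A$.
2. If $A$ is $K$-simple, then $P$ is torsion of order at most $m_2$.

*Proof.* Take $\varphi:A'\to A$ and $P'$ from Theorem C. By Zarhin's trick [MB, IX.1], $Z=(A'\times A'^\vee)^4$ has a principal polarization $\lambda$ whose restriction to the first factor is the polarization of $\varphi^*L$.

Let $L_Z$ be the pullback of the Poincaré bundle by $(1,\lambda)$. It is symmetric and ample, has $h^0(L_Z)=2^{8g}$, and restricts to $\varphi^*L^2$. Viewing $P'$ in the first factor, we have $\hat h_{L_Z}(P')=2\hat h_L(P)$. Since $\deg\varphi$ is a power of $p$ and $\mu_\ell\subset k$, the variety $Z$ is full.

Let $Z'\subset Z$ be any abelian subvariety. The map $Z^\vee\to Z'^\vee$ is smooth and surjective, so $\omega_{Z'^\vee}$ is a subsheaf of $\omega_{Z^\vee}$. By (2.2), Theorem C and (6.1),
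$$h(Z')=h(Z'^\vee)\le8g\cdot6g^2p^{2g}Df\le\kappa f,$$
where $\kappa$ depends only on $p$ and $g$.

Apply Proposition 6.3 to $(Z,L_Z,P')$. Apply it again to the resulting subvariety and multiple of $P'$, and continue as long as the subvariety is full. There are at most $8g$ steps. At each step the degree and the multiplier are bounded in terms of $p$ and $g$. So a sufficiently small $c_2$ makes every application valid.

We end with an abelian subvariety $Z'\subset Z$ that is not full, and $mP'\in Z'$ for some $1\le m\le m_2$.

If $\mathbb ZP$ were dense in $A$, then $\mathbb ZmP'$ would be dense in $A'$. Then $Z'$ would contain $A'$ and would be full. This proves (1). If $A$ is simple, every nonzero abelian subvariety of $Z$ is full. So $Z'=0$ and $mP=\varphi(mP')=0$. ∎

## 7. Proofs of the main theorems

We may take all constants monotone in the dimension.

### Proof of Theorem A

First let $K=k(t)$. A simple traceless $A$ has $f(A)>0$. By Proposition 6.4, its rational torsion is killed by $m_2!$.

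A general traceless $A$ has a filtration with at most $g$ simple traceless quotients. Its rational torsion is therefore killed by $(m_2!)^g$, and has order at most $(m_2!)^{2g^2}$.

For arbitrary $A$, let $A_0$ be the image of $\tau$. Then $A/A_0$ is traceless and $A_0(K)_{\rm tors}=\tau(\mathrm{Tr}(A)(k)_{\rm tors})$. This gives the index bound over $k(t)$.

Now let $K$ have gonality at most $d$, and choose $t$ with $[K:k(t)]$ minimal. The extension is separable, since otherwise $t$ would be a $p$-th power in $K$. The Weil restriction
$$R=\mathrm{Res}_{K/k(t)}A$$
is an abelian variety of dimension at most $gd$. By adjunction, it has the same rational points and the same trace as $A$. The index bound follows.

Each field $K^{1/p^e}$ has the same gonality as $K$, and a traceless variety stays traceless over it [Co, §6]. This gives the bound over $K^{\rm perf}$ and completes part (1).

For part (2), first let $m=1$. The constant field $\mathbb F_q$ of $K$ has $q\le p^d$. Apply part (1) over $K\overline{\mathbb F}_p$. The trace is defined over $\mathbb F_q$, and $\tau$ is Galois-equivariant and injective on $\overline{\mathbb F}_p$-points [Co, §6]. So the $K$-rational points in its image come from $\mathrm{Tr}(A)(\mathbb F_q)$. This group has order at most $(1+\sqrt q)^{2g}$.

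For general $m$, let $\Gamma\subset A(K)$ be a finite subgroup. Spread $A$ out over a finite flat cover, of degree at most $d$, of a dense open subset of $\mathbb A^m_{\mathbb F_p}$. Shrink this open set so that $\Gamma$ extends to pairwise disjoint sections.

The open set has a point over the infinite field $\mathbb F_p(t)$. Specializing above it embeds $\Gamma$ in the rational points of an abelian variety over an extension of $\mathbb F_p(t)$ of degree at most $d$. The case $m=1$ applies. ∎

### Proof of Theorem B

Implied constants below depend only on $p,g,d$. They absorb the bounded change in normalization from §6.

Keep $R$ as above. The norm of $L$ is a symmetric ample bundle $L_R$ on $R$; geometrically it is the exterior product of the conjugates of $L$. The point $\widetilde P\in R(k(t))$ corresponding to $P$ has $\hat h_{L_R}(\widetilde P)=\hat h_L(P)$.

Let $R_1$ be the identity component of the Zariski closure of $\mathbb Z\widetilde P$. If $R_1=0$, then $P$ is torsion and there is nothing to prove.

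The image of $\widetilde P$ in $R/R_1$ is torsion, and $\mathrm{Tr}(R)\to\mathrm{Tr}(R/R_1)$ is surjective. By Theorem A, there are $1\le m\ll1$ and a torsion point $P_0\in R(k(t))$ such that
$$P_1=m\widetilde P-P_0\in R_1(k(t)).$$
The group $\mathbb ZP_1$ is dense in $R_1$. So Proposition 6.4 gives
$$\hat h_L(P)=m^{-2}\hat h_{L_R}(P_1)\gg f(R_1).\tag{7.1}$$

If $f(R_1)=0$, then $R_1$ is isogenous to a constant variety. Every map from $\mathbb P^1$ to an abelian variety is constant, so $\hat h_L(P)=0$. Otherwise $f(R_1)\ge1$. This proves (1).

Suppose now that $\mathbb ZP$ is dense, so that $(R_1)_K\to A$ is surjective. Apply Theorem C to $(R_1,P_1)$ to obtain $(R',P')$. Let $A''$ be the quotient of $R'_K$ by the largest abelian subvariety in the kernel of $R'_K\to A$. Then $A''\to A$ is an isogeny.

Over the compositum of $K$ and $k(t)(R_1[\ell])$, the bundle $\omega_{A''}$ is a subsheaf of $\omega_{R'}$. Separable pullback multiplies $\mu_{\max}$ by the degree. So Theorem C and (6.1) give
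$$h_K(A'')\ll f(R_1).\tag{7.2}$$
Together with (7.1), this proves (2).

Finally let $g=1$, and let $e$ be the degree of $A''\to A$. Geometrically this isogeny is composed of Frobenius maps, Verschiebungen and isogenies of degree prime to $p$. These multiply the stable height by $p$, $p^{-1}$ and $1$ respectively. Hence $h_K(A)\le e\,h_K(A'')$.

Let $P''\in A''(K)$ be the image of $P'$, and let $L''=\mathcal O_{A''}([0])$. The map $R'\to\mathrm{Res}_{K/k(t)}A''$ has finite kernel, because its composite to $R$ does. So the norm of $L''$ pulls back to an ample bundle on $R'$. Proposition 6.4 gives $\hat h_{L''}(P'')\gg f(R')=f(R_1)$. Therefore, by (7.2),
$$m^2\hat h_L(P)\ge e\,\hat h_{L''}(P'')\gg e\,h_K(A'')\ge h_K(A).$$
This proves (3). ∎

### The minimum over the isogeny class is necessary

**Proposition 7.1.** Let $E/K$ be a non-isotrivial elliptic curve with independent points $P_1,P_2\in E(K)$. For infinitely many powers $q$ of $p$, the surface $A=E\times E^{(q)}$ has a principal polarization $\lambda$ and a rational point $P$ with $\mathbb ZP$ dense, such that
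$$h_K(A)=(1+q)h_K(E),\qquad \hat h_L(P)=O(\sqrt q).$$
Here $L$ is the pullback of the Poincaré bundle by $(1,\lambda)$.

*Proof.* Let $s$ be a power of $p$. For $p$ odd and for $p=2$ respectively, put
$$B=\begin{pmatrix}s^2+2s+2&2\\2&s^2-2s+2\end{pmatrix},\qquad B=\begin{pmatrix}2s^2+2s+1&1\\1&2s^2-2s+1\end{pmatrix}.$$
This matrix is positive definite, with determinant $q=s^4$ or $q=4s^4$. Its entries have greatest common divisor $1$ and size $O(\sqrt q)$.

Its Smith form is $\mathrm{diag}(1,q)$, so some primitive vector $v$ satisfies $Bv\equiv0\pmod q$. Choose $U\in\mathrm{GL}_2(\mathbb Z)$ with second column $v$. Then
$$U^{t}BU=\begin{pmatrix}a&qb\\qb&qc\end{pmatrix}\qquad\text{with }a,b,c\in\mathbb Z.$$

Let $F_q:E\to E^{(q)}$ be Frobenius and $V_q$ its dual. Put $\psi=(1,F_q):E^2\to A$ and
$$\lambda=\begin{pmatrix}a&bV_q\\bF_q&c\end{pmatrix}:A\to A^\vee.$$
Then $\psi^\vee\lambda\psi=U^tBU$ is a polarization of degree $q^2$. Since $\deg\psi=q$, the map $\lambda$ is a principal polarization.

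Take $P=\psi U^{-1}(P_1,P_2)$. It generates a dense subgroup because $\mathrm{End}(E)=\mathbb Z$. Its height is $\sum_{i,j}B_{ij}\langle P_i,P_j\rangle=O(\sqrt q)$, where $\langle\ ,\ \rangle$ is the Néron–Tate pairing. ∎

The constants in Theorems A and B depend on $p$, through Theorem C. I do not know whether those in Theorem A(1) and Theorem B can be chosen independently of $p$.
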